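# Almost periodic vortex patches for the Euler and quasi-geostrophic shallow-water equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hmidi and Roulley constructed quasi-periodic vortex patches near the disc for the quasi-geostrophic shallow-water equation, provided that the inverse Rossby radius $\lambda$ lies in a Cantor set. We prove that for every fixed $\lambda\ge0$, including the Euler equation, there are non-resonant invariant tori of analytic vortex patches arbitrarily close to the disc, of every finite dimension and of infinite dimension. In particular, there are vortex patches that are almost periodic in time but not quasi-periodic. We also show that the excited modes of the finite-dimensional tori can be prescribed when $\lambda$ lies outside a countable set.

## 1. Introduction

We consider
$$\partial_tq+v\cdot\nabla q=0,\qquad v=\nabla^\perp(\Delta-\lambda^2)^{-1}q\qquad\text{in }\mathbb R^2=\mathbb C.\tag{1}$$
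This is the quasi-geostrophic shallow-water (QGSW) equation for $\lambda>0$ and the Euler equation for $\lambda=0$. Put $G(r)=K_0(\lambda r)$ if $\lambda>0$, and $G(r)=-\log r$ if $\lambda=0$. Smooth, simple, positively oriented curves satisfying
$$\partial_tZ(t,s)=\frac1{2\pi}\int_{-\pi}^{\pi}G\big(|Z(t,s)-Z(t,s')|\big)\,\partial_sZ(t,s')\,ds'\tag{2}$$
bound a patch solution of (1). By Yudovich's theory, this solution and its particle trajectories are determined by the initial domain.

### Previous results

Hmidi and Roulley [1] fix finitely many modes and small amplitudes. They obtain quasi-periodic patches of Sobolev regularity for $\lambda$ in a Cantor set, which depends on the amplitudes and has asymptotically full measure. Their theorem gives no conclusion for a prescribed $\lambda$.

Parameters of the equation or of the equilibrium are used in the same way for generalized SQG [2], for Euler-$\alpha$ [3], and for Euler in a disc [4] or near annuli [5]. Berti, Hassainia and Masmoudi [6] construct quasi-periodic Euler patches near Kirchhoff ellipses, for most aspect ratios. Gómez-Serrano, Ionescu and Park [7] dispense with the external parameter for generalized SQG with $1<\alpha<2$. All these tori are finite-dimensional.

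Infinite-dimensional tori without external parameters were recently found for nonlinear Schrödinger equations [8, 9], for a perturbed mKdV equation [10], and for generalized Benjamin–Ono equations [11]. In those equations the nonlinearity has lower order than the dispersion, whereas the equation for the radius of a patch is quasi-linear. Almost periodic smooth Euler flows on flat tori have been obtained by gluing [12]. To my knowledge, no almost periodic, non-quasi-periodic motion of a single vortex patch was known for any $\lambda\ge0$.

### New results

Let $d\in\{1,2,\dots,\infty\}$, and let $j=(j_p)$ be an increasing sequence of $d$ positive integers. Below, $l$ denotes a finitely supported integer vector.

A *patch torus* with modes $j$ and frequency $\omega$ is given by a function $w(\varphi)=\sum w_le^{il\cdot\varphi}$ on $\mathbb T^d$ with
$$\|w-1\|_*:=\sum_l(1+|j\cdot l|)\,e^{|j\cdot l|}\,|(w-1)_l|<\tfrac12 .$$
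The curves $\theta\mapsto e^{i\theta}w(\varphi+j\theta)$ are then simple and analytic. We require that the enclosed domains $\mathcal D(\varphi)$ have area $\pi$, that $\varphi\mapsto\mathcal D(\varphi)$ is injective, and that $\mathbf 1_{\mathcal D(\varphi+\omega t)}$ solves (1) for every $\varphi$. The torus is *non-resonant* if $\omega\cdot l\ne0$ for all $l\neq0$.

**Theorem A.** *Fix any $\lambda\ge0$, any $d\in\{1,2,\dots,\infty\}$ and any $\delta>0$. Let $m$ be sufficiently large, depending only on $\lambda$. If $\lambda=0$, every $m\ge3$ is allowed. Then (1) has a non-resonant patch torus of dimension $d$ with $\|w-1\|_*<\delta$, whose modes $m=j_1<j_2<\cdots$ are multiples of $m$.*

*For finite $d$ there is a family of such tori with the same modes, whose Lagrangian frequencies $\nu$ (Section 2) fill a set of positive measure in $\mathbb R^d$. For $d=\infty$, the solutions on the torus are almost periodic and not quasi-periodic.*

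**Theorem B.** *There is a countable set $\mathcal E\subset(0,\infty)$ with the following property. Let $\lambda\in(0,\infty)\setminus\mathcal E$, and let $2\le j_1<\dots<j_d$ be any finite set of modes. For all $a$ in a subset of $(0,\infty)^d$ of relative density one at the origin, there is a patch torus with these modes. It carries a solution with polar radius*
$$1+2\sum_pa_p\cos(j_p\theta+\omega_pt)+O(|a|^2),\qquad \omega_p=-j_p\,(I_1K_1-I_{j_p}K_{j_p})(\lambda)+O(|a|^2).$$
*For every $\Omega\in\mathbb R$ with at most one exception, the frequency $\omega-\Omega j$ seen in the rotating frame of [1] is non-resonant for almost every small $a$ in this set.*

Theorem B fixes the equation and selects amplitudes, whereas [1] fixes amplitudes and selects the equation. The omitted mode $1$ corresponds to translations. In Theorem A the modes are sparse and the amplitudes decay very fast. No stability statement is made.

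### Method

In a Lagrangian parametrization, the normal part of the linearized equation has constant coefficients up to order $-1$. This allows a short KAM theorem that tolerates resonances between normal frequencies (Section 4). We then add one high mode $J$ at a time. The key step is an explicit formula for the twist of the new mode as $J\to\infty$ (Section 6), whose sign survives the induction.

Several ideas come from earlier work:

- Adding modes successively is due to Pöschel [13]; see also [8].
- Counterterms and approximate inverses go back to Moser [14] and Zehnder [15].
- The treatment of resonant blocks by determinants follows ideas of Bourgain [16] and You [17].
- Momentum is used as for travelling quasi-periodic water waves [18].
- The limit problem of Section 6 is a vorticity front, as in [19], here placed in a time-dependent linear flow.

No KAM theorem is quoted without proof.

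## 2. The equation on the torus

Until the last step of the proof of Theorem A, $d$ is finite. Constants may depend on $\lambda$ and $j$.

For $\beta\in\mathbb C^d$, let $\partial_\beta$ be the Fourier multiplier $\beta\cdot l$. Let $D$ be the multiplier $j\cdot l$, and $H$ the multiplier $\frac12\operatorname{sgn}(j\cdot l)$. The mean of $f$ is $\langle f\rangle$. For $0<\sigma\le1$, let $\mathcal A_\sigma$ be the Banach algebra with norm
$$\|f\|_\sigma=\sum|f_l|e^{\sigma|l|+|j\cdot l|},\qquad\text{and put}\quad\|f\|'_\sigma=\|f\|_\sigma+\|Df\|_\sigma .$$
Write $f^*(\varphi)=f(-\varphi)$, and $f_e,f_o$ for the even and odd parts. Call $f$ *reversible* if its Fourier coefficients are real. In that case $f^*=\bar f$, $f_e=\operatorname{Re}f$ and $f_o=i\operatorname{Im}f$.

For $\|w-1\|'_\sigma<\frac12$, put
$$E=(1+D)w,\qquad \Delta(\varphi,s)=e^{is}w(\varphi+js)-w(\varphi)=(e^{is}-1)X(\varphi,s).$$
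On functions of $(\varphi,s)$, the operation $*$ reverses both variables. We have $G(r)=-\frac12G_1(r^2)\log r^2+G_2(r^2)$, with $G_1,G_2$ entire and $G_1(0)=1$. Define $G_w(\varphi,s)=G(r)$, where $r^2=\Delta\Delta^*$ and $\log r^2=\log|e^{is}-1|^2+\log X+\log X^*$. Set
$$N(w)=\frac1{2\pi}\int_{-\pi}^\pi G_w\,e^{is}E(\varphi+js)\,ds,\qquad L\rho=\frac1{2\pi}\int_{-\pi}^\pi G_w\,\rho(\varphi+js)\,ds .$$

A *solution* is a triple $(w,c,\nu)$, with $w$ reversible and $c,\nu$ real, such that
$$F:=\partial_\nu w+cw-N(w)=0,\qquad \mathfrak a(w):=\langle wE^*\rangle=1.\tag{3}$$
For a solution, the curves
$$Z_\varphi(t,s)=e^{i(s+ct)}w(\varphi+js+\nu t)\tag{4}$$
satisfy (2) and bound $\mathcal D(\varphi+\omega t)$, where $\omega=\nu-cj$. The mean area of $\mathcal D(\varphi)$ is $\pi\mathfrak a(w)$. Area is conserved, so every $\mathcal D(\varphi)$ has area $\pi$ when $\nu$ is non-resonant.

Let $\mathbb L=\{l:j\cdot l=0\}$. Let $\Pi_0$ be the projection onto the modes in $\mathbb L$, and $\Pi=1-\Pi_0$. Let $\mathcal M_\sigma$ be the space of matrices indexed by $\mathbb Z^d\setminus\mathbb L$ that are invariant under simultaneous translation of both indices by $\mathbb L$ and have finite norm
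$$\|M\|_\sigma=\sup_{l'}|j\cdot l'|\sum_l|M_{ll'}|\,e^{\sigma|l-l'|+|j\cdot(l-l')|}.$$
This is a Banach algebra acting on $\Pi\mathcal A_\sigma$. An operator is *even* or *odd* if it commutes or anticommutes with $*$. The central object is the odd operator
$$A=\partial_\nu-DL.$$
Note that $\Pi_0A=\partial_\nu\Pi_0$.

**Lemma 1.** *On the ball $\|w-1\|'_\sigma<\frac12$, the map $N$ is holomorphic and bounded into $\mathcal A_\sigma$, and $L$ is bounded on $\mathcal A_\sigma$. On the range of $\Pi$ we have $A=\partial_\nu-H-B(w)$, where $B$ is holomorphic into $\mathcal M_{\sigma-\delta}$ with norm $O(\delta^{-3})$.*

*Proof.* The mode $l$ of $w$ enters $X$ with the factor $(e^{i(1+j\cdot l)s}-1)/(e^{is}-1)$. Hence $\|X-1\|_\sigma<\frac12$ and $\|\partial_s^kX\|_{\sigma-\delta}=O(\delta^{-k})$. The assertions on $N$ and $L$ follow.

Moreover, $G_w+\log|e^{is}-1|$ is a smooth function of $s$ plus a smooth multiple of $|e^{is}-1|^2\log|e^{is}-1|$. Two integrations by parts give
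$$\ell(\varphi,n):=\frac1{2\pi}\int_{-\pi}^\pi G_we^{ins}ds=\frac1{2|n|}+O(\delta^{-2}n^{-2})\quad\text{in }\mathcal A_{\sigma-\delta},\quad n\neq0.\tag{5}$$
Finally, $DLe^{il\cdot\varphi}=e^{il\cdot\varphi}(n+D)\ell(\varphi,n)$ with $n=j\cdot l$. ∎

At the disc $w=1$, the operator $DL$ is the multiplier $\varpi_{j\cdot l}$. Here $\varpi_n=n(I_{|n|}K_{|n|})(\lambda)$ for $\lambda>0$ (see [1]) and $\varpi_n=\frac12\operatorname{sgn}n$ for $\lambda=0$. The disc solves (3) with $c=\varpi_1>0$.

From now on, a prime on $F$, $N$ or $\mathfrak a$ denotes the derivative in $w$. Thus $\mathfrak a'[h]=2\langle hE^*\rangle$.

**Lemma 2.** *Let $\tau$ be odd, let $h$ be arbitrary, and put $\rho_p=(E^*\partial_{e_p}w)_o$. Then*
$$F'[\tau E]=(\partial_\nu\tau)E+\tau(1+D)F,\tag{6}$$
$$A(hE^*)_e=\big(E^*F'[h]-h\,((1+D)F)^*\big)_o,\tag{7}$$
$$A\rho_p=\big(E^*\partial_{e_p}F-\partial_{e_p}w\,((1+D)F)^*\big)_e.\tag{8}$$

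*Proof.* By holomorphy we may take reversible functions and real $c,\nu$. Let $Z(s)=e^{is}w(\varphi+js)$, and let $V$ be the right side of (2). Then
$$Z_s=ie^{is}E,\qquad V=ie^{is}N,\qquad V_s=-e^{is}(1+D)N.$$
The variation $e^{is}\tau E$ is a real multiple of $Z_s$, hence a reparametrization. Therefore $N'[\tau E]=\tau(1+D)N$, which gives (6).

Write $a\wedge b=\operatorname{Im}(\bar ab)$. The stream function $\Psi=-\frac1{2\pi}G*\mathbf 1_{\mathcal D}$ satisfies $V=i\nabla\Psi(Z)$. Consequently
$$V\wedge Z_s=-\partial_s\Psi(Z),\qquad \delta(\Psi(Z))=\delta Z\wedge V-L(\delta Z\wedge Z_s).$$
Varying the first identity gives $\delta V\wedge Z_s+\delta Z\wedge V_s=\partial_sL(\delta Z\wedge Z_s)$. For $\delta Z=e^{is}h$ this reads
$$DL\operatorname{Re}(h\bar E)=i\operatorname{Im}\big(\bar EN'[h]-h\,\overline{(1+D)N}\big).$$
Subtract it from $\partial_\nu\operatorname{Re}(h\bar E)=i\operatorname{Im}\big(\bar E(\partial_\nu+c)h-h\,\overline{(\partial_\nu+c)E}\big)$ to obtain (7).

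This computation also applies to non-reversible variations, if $N$ is defined with $\bar w$ in place of $w^*$. For $h=\partial w/\partial\varphi_p$ the variation of $F$ is $\partial F/\partial\varphi_p$, and we obtain (8). ∎

## 3. Regular solutions

A partition of $\mathbb Z^d\setminus\mathbb L$ into finite *blocks* is *admissible* if:

- it is invariant under $l\mapsto-l$ and under translations by $\mathbb L$;
- every $l$ with $|j\cdot l|$ large forms a singleton;
- $C_0=\{\pm e_1,\dots,\pm e_d\}$ is a block.

Modulo $\mathbb L$ there are then finitely many non-singleton blocks, so sizes and diameters are bounded.

Suppose that a solution depends only on $\varphi_1,\dots,\varphi_{d_0}$. Call these angles *active* and the others *passive*. The solution is *regular* if the following hold for some $\sigma>0$ with $\|w-1\|'_\sigma<\frac12$.

**(R1)** There are an admissible partition, a real even $U$ with $U^{\pm1}\in1+\mathcal M_\sigma$, and a real odd block-diagonal $M\in\mathcal M_\sigma$ such that
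$$AU=U\Lambda,\qquad\Lambda=\partial_\nu-H-M,$$
on the range of $\Pi$. Both $U$ and $M$ commute with translations of the passive angles, and $\Lambda e^{i\varphi_p}=0$ for passive $p$.

**(R2)** The matrix $\Xi=\big((U^{-1}\Pi\rho_p)_{e_{p'}}\big)_{p',p\le d_0}$ is invertible.

**(R3)** For each active $p$ there are $c^p\in\mathbb R$ and a reversible $w^p\in\mathcal A_\sigma$, independent of the passive angles, with
$$F'[w^p]+c^pw+\partial_{e_p}w=0,\qquad\mathfrak a'[w^p]=0.$$
We put $c^\sharp=\sum_{p\le d_0}\nu_pc^p$.

**(R4)** For every $R$ there are $\gamma,\tau>0$ such that each of the quantities
$$|\nu\cdot l|,\qquad \operatorname{dist}(0,\operatorname{spec}\Lambda_C)\ \ (l\in C\ne C_0),\qquad \operatorname{dist}(\operatorname{spec}\Lambda_C,\operatorname{spec}\Lambda_{C'})\ \ (l\in C-C',\ C\neq C')$$
is at least $\gamma|l|^{-\tau}$, whenever $l\ne0$ has passive components bounded by $R$.

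Let $S_{CC'}Y=\Lambda_CY-Y\Lambda_{C'}$. Its eigenvalues are the differences of those of $\Lambda_C$ and $\Lambda_{C'}$. In the situations of (R4), $\Lambda_C$ and $S_{CC'}$ have bounded dimension and norm $O(|l|)$. By Cramer's rule, the spectral conditions are therefore equivalent to polynomial lower bounds on their determinants, and to polynomial upper bounds on their inverses.

At a regular solution, (8) gives $A\rho_p=0$. Since $\rho_p$ is odd and $\nu$ is non-resonant, $\Pi_0\rho_p=0$. If all angles are active, (R2) now shows that $\Lambda_{C_0}$ annihilates all odd vectors. It maps even vectors to odd ones, so
$$\Lambda_{C_0}^2=0.\tag{9}$$

### The linearized equation

Fix a regular solution. All functions in this subsection have finitely many passive frequencies, and we allow an arbitrarily small loss in $\sigma$.

*Tangential step.* If $(E^*f)_o=0$, then $f/E$ is even. Put
$$c_1=\langle f/E\rangle,\qquad\tau=\partial_\nu^{-1}\big((f/E)_e-c_1\big).\tag{10}$$
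Then $F'[\tau E]+c_1E=f$ by (6), and $\mathfrak a'[\tau E]=0$.

For passive $p$, the even function $\rho=U(2\cos\varphi_p)$ satisfies $A\rho=0$. By (7) and the tangential step, there is a reversible $h_p=\rho/E^*+\tau E$, with passive frequencies $\pm e_p$, such that $F'[h_p]=0$.

Put $v_p=\partial_{e_p}h_p$ for passive $p$ and $v_p=\partial_{e_p}w$ for active $p$. For passive $p$, redefine
$$\rho_p=(E^*v_p)_o=U(e^{i\varphi_p}-e^{-i\varphi_p}).$$
This extends $\Xi$ by an identity block to an invertible $d\times d$ matrix.

**Lemma 3.** *Let $f$ have passive frequencies in a finite set $\Sigma=-\Sigma$. Let $f_0$ be a constant, with $f_0=0$ if $0\notin\Sigma$. Then*
$$F'[h]+c_1w+\sum_{p>d_0}\beta_pv_p=f,\qquad\mathfrak a'[h]=f_0$$
*has a solution in which $h$ has passive frequencies in $\Sigma$. Moreover, $c_1=0$ unless $0\in\Sigma$, and $\beta_p=0$ unless $e_p\in\Sigma$. If $f$ is reversible and $f_0$ is real, then $h$ is reversible and $c_1,\beta$ are real.*

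*Proof.* Put $u=(E^*f)_o$ and
$$\rho^0=\tfrac12f_0+\partial_\nu^{-1}\Pi_0u,\qquad u'=U^{-1}(\Pi u+DL\rho^0),\qquad\beta=\Xi^{-1}(u'_{e_p})_{p\le d}.$$
The odd function $u'-\sum\beta_pU^{-1}\Pi\rho_p$ vanishes on $C_0$. Hence we may define the even function
$$\rho=\rho^0+U\Lambda^{-1}\Big(u'-\sum_{p\le d}\beta_pU^{-1}\Pi\rho_p\Big).$$
It satisfies $A\rho+\sum\beta_p\rho_p=u$.

By (7), the tangential step applies to $f-F'[\rho/E^*]-\sum\beta_pv_p$. It gives $h=\rho/E^*+\tau E$ with
$$F'[h]+c_1E+\sum_{p\le d}\beta_pv_p=f,\qquad\mathfrak a'[h]=f_0.$$
Since $E=w+\sum_{p\le d_0}j_pv_p$, subtracting $\sum_{p\le d_0}(\beta_p+c_1j_p)(w^p,c^p)$ from $(h,c_1)$ removes the active terms. The remaining assertions can be read off these formulas. ∎

### Formal series and twist

Denote the regular solution by $(w^0,c^0,\nu^0)$. Introduce variables $\eta_p$ for active $p$, and $a_p$ and $\xi_p=a_p^2$ for passive $p$. We construct a formal solution $w(\eta,a),c(\eta,\xi),\nu(\eta,\xi)$ of (3) with $\nu_p=\nu^0_p+\eta_p$ for active $p$ and
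$$w=w^0+\sum a_ph_p+\sum\eta_pw^p+\cdots,\qquad c=c^0+\sum\eta_pc^p+\cdots.$$
It obeys the *selection rule*: the coefficient of $\eta^\beta a^\alpha$ contains only passive frequencies $k$ with $|k_p|\le\alpha_p$ and $k_p\equiv\alpha_p\pmod 2$.

Indeed, at total degree $n\ge2$ the unknown terms of $F$ are
$$F'[w_n]+c_nw^0+\sum_{p>d_0}\nu_{p,n-1}a_pv_p .$$
The known terms obey the selection rule. Apply Lemma 3 to each monomial. A contribution to $c_n$ occurs only for a monomial in $(\eta,\xi)$. A contribution to $\beta_p$ occurs only for $a_p$ times such a monomial. This closes the induction.

The *twist* is the matrix $T=(\partial\nu_p/\partial\xi_{p'})(0)$, with $p,p'$ passive. If $T$ is invertible, we may regard $c$ as a formal function of $\nu$, and we put
$$c^\flat=\nu^0\cdot\nabla_\nu c(\nu^0).$$

## 4. A KAM theorem

**Proposition 4.** *Let $(w^0,c^0,\nu^0)$ be regular, with at least one passive angle and with invertible twist. Let $q\ge2$. There are $\sigma'>0$ and truncations $\hat w,\hat c,\hat\nu$ of the formal series, of degree at least $3$, such that the following holds for small $\varepsilon$. The set*
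$$O_0=\hat\nu\big(\{|\eta|\le\varepsilon,\ \varepsilon^2\le\xi_p\le\varepsilon\}\big)$$
*has a compact subset $O$ with $|O_0\setminus O|\le\varepsilon^q$. Each $\nu\in O$ carries a regular solution $(w,c,\nu)$ with all angles active and with the same partition. Moreover:*

1. *$\|w-\hat w\|'_{\sigma'}+|c-\hat c|\le\varepsilon^q$. For each formerly passive $p$, $w$ has a nonzero Fourier coefficient with passive index $e_p$ or $-e_p$.*
2. *$M:O\to\mathcal M_{\sigma'}$ is Lipschitz.*
3. *$c^\sharp\to c^\flat$ uniformly on $O$ as $\varepsilon\to0$. If $c^0+\Omega\ne c^\flat$ and $\varepsilon$ is small, then $\nu-(c+\Omega)j$ is non-resonant for almost every $\nu\in O$.*

*Proof.* **Step 1: initial approximation.** Let $U^0,M^0,\Lambda^0$ be the data of (R1). Inserting the formal series gives
$$(U^0)^{-1}AU^0=\Lambda^0+\partial_{\nu-\nu^0}+R(\eta,a),\qquad R(0,0)=0.$$
We solve formally
$$(\Lambda^0+\partial_{\nu-\nu^0}+R)(1+Y)=(1+Y)(\Lambda^0+\partial_{\nu-\nu^0}-M'),$$
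with $Y$ even and $M'$ odd and block-diagonal. At degree $n$ the equation prescribes $[\Lambda^0,Y_n]+M'_n$. Its block-diagonal part defines $M_n'$, and the rest is solved by inverting the $S_{CC'}$, using (R4). The selection rule, applied to the passive part of $l-l'$, is preserved, because $\Lambda^0$ commutes with passive translations.

Truncate all series at degree $2P$, where $P$ is fixed below. The map $(\eta,\xi)\mapsto\hat\nu$ is locally biholomorphic. With $a_p=\sqrt{\xi_p}$, the truncations of $w$, $c$, $U^0(1+Y)$ and $M^0+M'$ become holomorphic functions $w_0,c_0,U_0,M_0$ of $\nu$ on the complex $\varepsilon^3$-neighbourhood of $O_0$. They satisfy (3) and the conjugacy in (R1) up to errors $O(\varepsilon^{P+1/2})$. Also $\|\nabla_\nu M_0\|=O(1/\varepsilon)$.

Let $\Xi_0$ be the $d\times d$ matrix of (R2) formed from $w_0$ and $U_0$. After division of each passive column by $a_p$, it tends to the extended matrix $\Xi$ as $\varepsilon\to0$. Hence $\|\Xi_0^{-1}\|=O(1/\varepsilon)$.

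Choose $l_C\in C$ for each block. By the selection rule, changing $a_p$ to $-a_p$ conjugates $M_0$ by the diagonal matrix $(-1)^{l_p}$. Writing $\Lambda_0=\partial_\nu-H-M_0$, we conclude that the characteristic polynomial of $\Lambda_{0,C}-\nu\cdot l_C$ is even in every $a_p$. Therefore:

$(\dagger)$ *Its coefficients are holomorphic in $\nu$ and bounded on a fixed ball about $\nu^0$, uniformly in $C$ and $\varepsilon$.*

**Step 2: iteration.** Let $q_0$ be the square of the largest block size. Put
$$\tau_0=q+d+1,\qquad\tau_1=q_0(\tau_0+d+q+2),\qquad\tau_2=\tau_1+q_0+2,$$
$$K_n=\varepsilon^{-(3/2)^n},\qquad r_n=K_n^{-\tau_2},\qquad\varepsilon_n=K_n^{-P}.$$
At step $n$ we decrease $\sigma$ by $K_n^{-1/2}$. The total loss tends to zero with $\varepsilon$. Write $x\prec y$ if $x\le K_n^{C}y$ for small $\varepsilon$, where the exponent $C$ is independent of $n$ and $P$.

We construct decreasing compact sets $O_n$ and functions $w_n,c_n,U_n,M_n$, holomorphic on the complex $r_n$-neighbourhood $V_n$ of $O_n$. They have the required parities, and the required reality properties for real $\nu$. They satisfy
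$$\|F_n\|+|\mathfrak a(w_n)-1|+\|R_n\|\le\varepsilon_n,\qquad R_n:=U_n^{-1}A(w_n)U_n-\Lambda_n,\tag{11}$$
and their increments from $n$ to $n+1$ are at most $\varepsilon_n^{3/4}$ on $V_{n+1}$. For $w_n$ we use the primed norm.

For large $P$ and small $\varepsilon$, the bound on the increments keeps $w_n$ in a fixed smaller ball and keeps $U_n^{\pm1}$ and $M_n$ bounded. It also gives $\|\Xi_n^{-1}\|=O(K_0)$. By Cauchy's estimate, $\|\nabla_\nu M_n\|=O(K_0)$ within distance $r_n/2$ of $O_n$.

Put $K=K_n$. Let $O_{n+1}$ consist of the $\nu\in O_n$ such that
$$\begin{aligned}|\nu\cdot l|&\ge K^{-\tau_0}&&(0<|l|\le K),\\ |\det\Lambda_{n,C}|&\ge K^{-\tau_1}&&(C\ne C_0,\ \operatorname{dist}(0,C)\le K),\\ |\det S_{n,CC'}|&\ge K^{-\tau_1}&&(C\ne C',\ \operatorname{dist}(C,C')\le K).\end{aligned}\tag{12}$$
The corresponding inverses are $O(K^{\tau_1+q_0-1})$. This remains true on $V_{n+1}$, since the operators vary there by $O(Kr_{n+1})$.

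*Correction of the solution.* Apply the formulas of Lemma 3, with all angles active, to $(f,f_0)=(-F_n,1-\mathfrak a(w_n))$. Use $U_n$ and $\Lambda_n$, and let $(w^p,c^p)$ be the derivative of $(w_n,c_n)$ with respect to the parameter $\nu_p$. Restrict each inverse to the modes and blocks listed in (12). This gives a correction $(h,c_1)\prec\varepsilon_n$.

The proof of Lemma 3 now has five sources of error:

- the terms containing $F_n$ in (6) and (7);
- the remainder $R_n$;
- the defect in (R3), which is the parameter derivative of $(F_n,\mathfrak a(w_n))$ and is $O(\varepsilon_n/r_n)$;
- the discarded Fourier tails, which gain a factor $e^{-K^{1/3}}$;
- the functions $\Pi_0\rho_p$, which are $\prec\varepsilon_n+e^{-K^{1/3}}$ by (8), (12) and $\Pi_0A=\partial_\nu\Pi_0$.

Each of them multiplies a quantity $\prec\varepsilon_n$. Including the Taylor remainder, the error in (3) at $(w_{n+1},c_{n+1})=(w_n+h,c_n+c_1)$ is $\prec\varepsilon_n^2$.

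*Correction of the conjugacy.* By Lemma 1, $R:=U_n^{-1}A(w_{n+1})U_n-\Lambda_n\prec\varepsilon_n$. Write $R=R^{\rm d}+R^<+R^>$, where $R^{\rm d}$ is the block-diagonal part and $R^<$ is the part joining distinct blocks at distance at most $K$. Solve $[\Lambda_n,Y]=-R^<$ by (12). The weights in the matrix norm are comparable within blocks, so $Y\prec\varepsilon_n$. With $U_{n+1}=U_n(1+Y)$ and $M_{n+1}=M_n-R^{\rm d}$ we get
$$R_{n+1}=(1+Y)^{-1}(R^>+RY-YR^{\rm d})\prec\varepsilon_n^2 .$$

Since $\varepsilon_{n+1}=\varepsilon_n^{3/2}$, the induction closes if we first take $P$ large and then $\varepsilon$ small.

**Step 3: measure.** Take cutoffs equal to $1$ near $O_{n+1}$, supported in its $r_{n+1}/2$-neighbourhood, and with $C^{q_0}$ norm $O(r_{n+1}^{-q_0})$. Multiply the successive increments of the coefficients of the characteristic polynomial of $\Lambda_{n,C}-\nu\cdot l_C$ by these cutoffs. By $(\dagger)$ and Cauchy's estimates, for large $P$ this extends the coefficients from $O_n$ to a fixed real ball, with $C^{q_0}$ bounds independent of $n$, $C$ and $\varepsilon$.

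Each determinant in (12) is then a real function of the form
$$(\nu\cdot k)^{q'}+\sum_{s<q'}b_s(\nu)(\nu\cdot k)^s,\qquad q'\le q_0.$$
Here $k=l_C$ or $k=l_C-l_{C'}$, and the $b_s$ are bounded in $C^{q_0}$. Its $q'$-th derivative in the direction of $k$ is $q'!\,|k|_2^{q'}+O(|k|^{q'-1})$, which is at least $1$ for $|k|\ge k_0$. By the standard sublevel estimate for a function with a derivative bounded below, such a condition removes measure $O(K^{-\tau_1/q_0})$.

For $|k|<k_0$ nothing is removed when $\varepsilon$ is small. Indeed, (R4) bounds these determinants uniformly from below at the base solution, while $\nu-\nu^0$ and $M_n-M^0$ tend to zero with $\varepsilon$.

If $|j\cdot l_C|\ge K^{\tau_0+1}$ in the last line of (12), both blocks are singletons with the same sign of $j\cdot l$. The determinant is then $\nu\cdot k+O(K^{-\tau_0-1})$, and the first line of (12) suffices. Modulo $\mathbb L$, only $O(K^{d+\tau_0+1})$ determinant conditions remain. Thus
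$$|O_n\setminus O_{n+1}|=O\big(K^{d-\tau_0}+K^{d+\tau_0+1-\tau_1/q_0}\big)=O(K^{-q-1}).$$
The set $O=\bigcap O_n$ therefore satisfies the measure estimate.

**Step 4: the limit.** On $O$, all the functions and their first parameter derivatives converge. This gives (3), (R1), (R2) and (R3). For (R4), use (12) at the first $n$ with $K_n\ge|l|$. Then $K_n\le\max(K_0,|l|^{3/2})$, and the later increments are negligible.

The estimate in assertion 1 follows from the bound on the increments. By the selection rule, the part of $w$ with passive index $\pm e_p$ is $a_p(h_p+O(\varepsilon))+O(\varepsilon^q)$. This is nonzero, since $a_p\ge\varepsilon$. Assertion 2 follows from $\sum\varepsilon_n^{3/4}/r_{n+1}<\infty$.

The cutoffs of Step 3 extend $c$ to a $C^1$ function. Its gradient on $O$ is $(c^p)$ and tends to $\nabla\hat c(\nu^0)$, so $c^\sharp\to c^\flat$. Suppose that $\nu\cdot l=(c+\Omega)\,j\cdot l$ on a set of positive measure, with $l\neq0$. At a density point, $l=(j\cdot l)\nabla c$. Hence $j\cdot l\ne0$, and taking the scalar product with $\nu$ gives $c^\sharp=c+\Omega$. For small $\varepsilon$ this contradicts $c^\flat\ne c^0+\Omega$. ∎

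## 5. Choosing a new mode

We add a passive angle $y=\varphi_{d+1}$ with mode $J$. *Sector $k$* is the space of functions $f(\varphi)e^{iky}$. We norm it by $\|f\|_\sigma$, which does not depend on $J$.

**Lemma 5.** *Let a compact set $O\subset\mathbb R^d$ of positive measure carry regular solutions with all angles active, a common partition and Lipschitz $M$. Then there are $\nu\in O$ and a sequence of multiples $J\to\infty$ of $\gcd(j)$, with real numbers $\mu_J\to\frac12$, such that:*

1. *The solution at $\nu$ is regular on $\mathbb T^{d+1}$, with modes $j^+=(j,J)$, frequency $\nu^+=(\nu,\mu_J)$ and passive angle $y$.*
2. *On sectors $|k|\le3$, the operators $U^{\pm1}$, $\partial_{\nu^+}^{-1}$ (off the zero mode) and $\Lambda^{-1}$ (off the central block) are bounded uniformly in $J$, with any fixed loss in $\sigma$. Also $Ue^{iy}=e^{iy}+O(1/J)$.*
3. *For some $\gamma,\tau>0$ we have $|\nu^+\cdot l+\frac12|\ge\gamma(1+|l|)^{-\tau}$ for all $l\ne-e_{d+1}$.*

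*Proof.* **Lipschitz eigenvalues.** Pass to a subset of positive measure on which each non-singleton block has a constant number of distinct eigenvalues, and then to a small neighbourhood of a density point. There each spectral cluster consists of a single eigenvalue. It equals the normalized trace of the block on its Riesz subspace, so it is Lipschitz.

No block contains two points congruent modulo $\mathbb L$, since blocks are finite. We may therefore label the eigenvalues of $\Lambda_C$ as $\nu\cdot l-\mu_{j\cdot l}$, $l\in C$. The $\mu_n$ are real for large $|n|$, and $\mu_n-\frac12\operatorname{sgn}n=O(1/|n|)$ in Lipschitz norm. Put $\mu_0=0$.

Choose $l_J$ with $j\cdot l_J=J$. The map $(l,k)\mapsto l+kl_J$ identifies the new operator $A$ on sector $k$ with the old one plus the scalar $k(\mu_J-\nu\cdot l_J)$. Transport $U$, $M$ and the blocks by this map. The assertions on $U$ follow from the definition of the matrix norm. The transported blocks have eigenvalues
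$$e(l,k)=\nu\cdot l+k\mu_J-\mu_{j\cdot l+kJ},\qquad\text{and}\quad e(0,\pm1)=0.$$

Every divisor that we must control has the form $f=\nu\cdot l+k\mu_J+\vartheta$. Here $\vartheta$ is either a constant in $\{0,\pm\frac12,\pm1\}$, or $\mu_{n'}-\mu_n$ with $n-n'=j\cdot l+kJ$. Put $R=|l|+|k|$.

**Large $R$.** There are $\kappa_0,R_0>0$, independent of large $J$, such that the following holds for $R\ge R_0$. If $|l|\le\kappa_0|k|$, then $|f|\ge1$. Otherwise $\operatorname{Re}f$ increases in the direction of $l$ with slope at least $|l|_2-C|k|/J-C\ge1$. In both cases the set $\{|f|<t\}$ has measure $O(t)$.

Let $t=\gamma R^{-d-2}$. Remove the sets $\{|f|<t\}$ for constant $\vartheta$. Remove the sets $\{|f|<t^2\}$ for the $O(1/t)$ pairs with $\min(|n|,|n'|)\le C/t$. If $C$ is large, all other pairs then satisfy $|f|\ge t/2$.

The total measure removed is $O(\gamma)$, uniformly in $J$. For small $\gamma$, a set of $\nu$ of positive measure therefore survives for infinitely many $J$. Fix such a $\nu$ with $(\nu,1)$ rationally independent.

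**Bounded $R$.** Let $R<R_0$ and $J\to\infty$. The limit of $\nu\cdot l+k\mu_J$ is nonzero unless $(l,k)=0$. The limit of $\nu\cdot l+k\mu_J+\frac12$ is nonzero unless $(l,k)=(0,-1)$. For $k\ne0$,
$$e(l,k)\to\nu\cdot l+\tfrac12(k-\operatorname{sgn}k),$$
which is nonzero unless $(l,k)=(0,\pm1)$. Sector $0$ is covered by the old (R4). This proves assertions 2 and 3, and the first two bounds of the new (R4).

**The new partition.** Call two transported blocks *linked* if they share an eigenvalue, and merge the connected classes.

For distinct linked blocks, the labels of a common eigenvalue differ by some $(l,k)$ with $R<R_0$. The old (R4) forces $k\ne0$. Their values of $j^+\cdot l$ therefore differ by at least $J-C$. So for large $J$, two non-singleton blocks are never linked.

Consecutive singletons in a chain of links carry the same eigenvalue. Hence two blocks joined through singletons are equal or linked. It follows that every class contains at most one non-singleton block and is finite. By (9) and the bounds on $e(l,k)$, the class of the old central block is exactly $\{\pm e_1,\dots,\pm e_{d+1}\}$.

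Finally, fix $J$ and $(l,k)\ne0$ with $R<R_0$. As $|n|\to\infty$, the difference $\nu\cdot l+k\mu_J-\mu_n+\mu_{n'}$ tends to $\nu\cdot l+k\mu_J\ne0$. So only finitely many of these differences vanish, and the others are bounded away from zero. The link relation respects reflection and translation by the new $\mathbb L$. Thus the new partition is admissible, and the third bound of (R4) holds. Conditions (R1)–(R3) are inherited. ∎

**The case $d=0$.** The conclusions of Lemma 5 also hold for the disc, with the single passive mode $J$, $\mu_J=\varpi_J$, $U=1$ and $c^\sharp=0$. It suffices that $|\varpi_n-\frac12|\le\frac1{20}$ for all $n\ge J$. The eigenvalues $k\varpi_J-\varpi_{kJ}$ then increase with $k$, with gaps at least $\frac14$, except that both $k=\pm1$ give $0$. The condition holds for large $J$ by (5), and for all $J$ if $\lambda=0$.

## 6. The twist of a high mode

For a solution $(w,c,\nu)$, with $r^2=\Delta\Delta^*$, define
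$$\Gamma_1=-\frac1{4\pi}\,\mathrm{p.v.}\!\int_{-\pi}^\pi rG'(r)\,\frac{e^{is}E(\varphi+js)}{\Delta}\,ds,$$
and define $\Gamma_2$ in the same way with $\Delta^*$ in the denominator. Put
$$b=\frac1{EE^*},\qquad g=-b\left(\frac{(\partial_\nu+c-\Gamma_1)E-\Gamma_2E^*}{E}\right)_e .$$
These functions are real and even. With a small loss in $\sigma$, they depend continuously on $(w,c,\nu)$. They do not change when a passive angle is added. When $|\nu\cdot l+\frac12|$ has a polynomial lower bound, set
$$\mathcal K=\frac12\langle b^2\rangle+\sum_l\frac{g_l^2}{\nu\cdot l+\frac12}.\tag{13}$$
For the disc ($d=0$) we have $\mathcal K=\frac12+2g^2>0$.

**Lemma 6.** *Along the sequence of Lemma 5, including the case $d=0$, the twist $T_J$ satisfies $T_J/J^2\to-\mathcal K$. If $\mathcal K\ne0$, then also $c^\flat\to c^\sharp$.*

*Proof.* In this proof $w,c,E,\Delta,D$ refer to the $d$-dimensional solution. We use the algebra norm $\sum_k\|f_k\|_\sigma$ for $\sum f_k(\varphi)e^{iky}$, and we decrease $\sigma$ finitely many times. The sign $\equiv$ means equality up to a function independent of $y$. In the limit, $H$ denotes the multiplier $\frac12\operatorname{sgn}k$.

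**Step 1: the limit operator.** For small trigonometric polynomials $W$ of degree at most $3$ in $y$, let
$$\Phi_J(W)=J\big(N(w+W/J)-N(w)\big).$$
We claim that these holomorphic maps are uniformly bounded on a ball independent of $J$, locally uniformly in $w$. We also claim that they converge pointwise to a map $\Phi$ with
$$\Phi(W)\equiv HW+\Gamma_1W+\Gamma_2W^*-\frac1{4\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}\log\big((1+u)(1+u^*)\big)\big(E-iW_y(y+t)\big)\,dt,\tag{14}$$
where $u=(W(y+t)-W(y))/(itE)$.

The perturbed function $E$ is $\tilde E=E-iW_y+J^{-1}(1+D)W$. The perturbed chord is $\Delta(1+u_J)$, where, with $t=Js$,
$$u_J=\frac{e^{is}W(\varphi+js,y+t)-W(\varphi,y)}{J\Delta},\qquad\|u_J\|\le C\|W\|\min(1,|t|^{-1}).$$
Let $\mathcal G(s,x)=G(r\sqrt x)-G(r)$. It is holomorphic near $x=1$, vanishes at $x=1$, and equals $-\frac12\log x+O(|s|)$. We have
$$\Phi_J=\frac J{2\pi}\int G_we^{is}(\tilde E-E)\,ds+\frac J{2\pi}\int\mathcal G\big(s,(1+u_J)(1+u_J^*)\big)e^{is}\tilde E\,ds,$$
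where $E$ and $\tilde E$ are evaluated at $(\varphi+js,y+Js)$.

By (5), the first integral is bounded and tends to a limit $\equiv HW$. In the second, the term $J^{-1}(1+D)W$ of $\tilde E$ contributes $O(J^{-1}\log J)$ and may be dropped. Split
$$\mathcal G=\tfrac12rG'(r)(u_J+u_J^*)+O(\|u_J\|^2).$$
After the substitution $t=Js$, the remainder is dominated by $C\min(1,t^{-2})$. It converges to the corresponding part of (14).

The linear part has the form $\frac1{2\pi}\int f(s,Js)\,ds/s$, where
$$f(s,t)=\sum_{|k|\le6}f_k(s)e^{ikt},\qquad f_k(s)=f_k(0)+O(|s|),\qquad f(0,0)=0.$$
It is therefore bounded. By the Riemann–Lebesgue lemma it tends to
$$\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R}f(0,t)\frac{dt}t+\frac1{2\pi}\,\mathrm{p.v.}\!\int_{-\pi}^\pi f_0(s)\frac{ds}s .$$
The first term completes the integral in (14). In the $t$-average $f_0$, the only terms that depend on $y$ come from the products of $-W(\varphi,y)$ and $-W^*(\varphi,y)$ with $E(\varphi+js)$. They give $\Gamma_1W+\Gamma_2W^*$.

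This proves the claim. By Cauchy's formula, the Taylor coefficients of $\Phi_J$ are uniformly bounded and converge pointwise to those of $\Phi$.

**Step 2: bounds on the formal series.** Put $a=\alpha/J$. At $\eta=0$, write the formal solution as
$$w+J^{-1}W,\quad W=\alpha W_1+\alpha^2W_2+\alpha^3W_3+\cdots,\qquad \tilde c=c+J^{-1}c_2\alpha^2+\cdots,\qquad\nu_{d+1}=\mu_J+\kappa_J\alpha^2+\cdots.$$
Thus $T_J=J^2\kappa_J$. After multiplication by $J$, the equations (3) become
$$(\partial_\nu-i\nu_{d+1}\partial_y+\tilde c)W+J(\tilde c-c)w=\Phi_J(W),\qquad2\langle WE^*\rangle+J^{-1}\mathfrak a(W)=0 .$$

On sectors $|k|\le3$, every operation in Lemma 3 is bounded uniformly in $J$, by Lemma 5, (5) and Step 1. So is the quadratic form $J^{-1}\mathfrak a$. Hence, order by order, $W_1,W_2,c_2,W_3,\kappa_J$ are bounded. The same argument at order $\alpha\eta_p$, using the local uniformity in $w$, bounds $\nabla_\eta\nu_{d+1}$. Since
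$$c^\flat=c^\sharp+\frac{c_2}{J\kappa_J}\big(\mu_J-\nu\cdot\nabla_\eta\nu_{d+1}\big),$$
the second assertion of the lemma follows from the first.

By compactness, pass to a subsequence along which these coefficients converge, with $\kappa_J\to\kappa$. It remains to show that $\kappa=-\mathcal K$. The limiting cubic polynomial $W$ obeys the selection rule and
$$(\partial_\nu-i\nu_y\partial_y+c)W\equiv\Phi(W)+O(\alpha^4),\qquad\nu_y=\tfrac12+\kappa\alpha^2,\qquad(W_1E^*)_e=2\cos y.\tag{15}$$

**Step 3: the limit equation as a graph.** Take $\alpha$ real and small, and write $W=E(\psi+i\chi)$ with $\psi,\chi$ real. Let $x=y+\chi$, and define $f$ by $\psi(\varphi,y)=f(\varphi,x)$. A dot denotes $\nu\cdot\partial_\varphi$, and $\mathrm d_t=\nu\cdot\partial_\varphi+\nu_y\partial_y$. Write $\delta$ for the increment between $y$ and $y+t$. Then
$$(1+u)(1+u^*)=\Big(\frac{\delta x}t\Big)^2\Big(1+\Big(\frac{\delta\psi}{\delta x}\Big)^2\Big),\qquad\frac iE(E-iW_y)=\psi_y+ix_y .$$
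Recall that $iH\psi=\frac1{2\pi}\mathrm{p.v.}\int\delta\psi\,dt/t$. Integration by parts gives
$$-\frac1{2\pi}\,\mathrm{p.v.}\!\int\log\frac{\delta x}t\,\psi_y(y+t)\,dt=(iHf)(x)-iH\psi,$$
$$-\frac1{2\pi}\,\mathrm{p.v.}\!\int\log\frac{\delta x}t\,x_y(y+t)\,dt=-iH\chi .$$
Multiplying (15) by $i/E$, we obtain, up to $O(\alpha^4)$,
$$\mathrm d_t\psi\equiv iHf+\mathcal C(f)+m_1\psi+m_2\chi,\qquad\mathrm d_t\chi\equiv\mathcal Q(f)+m_3\psi+m_4\chi .$$
Here $m_1,\dots,m_4$ are real functions of $\varphi$, and
$$\mathcal Q(f)=-\frac1{4\pi}\int\Big(\frac{f(x+t)-f(x)}t\Big)^2dt,\qquad\mathcal C(f)=-\frac1{4\pi}\int\Big(\frac{f(x+t)-f(x)}t\Big)^2f_x(x+t)\,dt.$$

The definition of $g$ says that $m_3=g/b$. Passing to the limit in (6) with $\tau=i\sin y$ gives $m_2=m_4=0$. Passing to the limit in (7) with $h=bE\cos y$, and using (5), gives $m_1=\dot b/b$.

Write $f=f_0(\varphi)+b\zeta$, where $\zeta$ has zero $x$-mean, and put $\mathcal V(\varphi,x)=\nu_y+\mathrm d_t\chi$. Since $\mathrm d_t\psi=\dot f+\mathcal Vf_x$, we obtain, up to $O(\alpha^4)$,
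$$\dot\zeta+\mathcal V\zeta_x\equiv iH\zeta+b^2\mathcal C(\zeta),\qquad\mathcal V\equiv g\zeta+b^2\mathcal Q(\zeta).\tag{16}$$

**Step 4: computation of $\kappa$.** By (15) and the selection rule, $\zeta=\alpha\zeta_1+\alpha^2\zeta_2+\cdots$, with $\zeta_1=2\cos x$ and $\zeta_2=z(\varphi)e^{2ix}+\text{c.c.}$ The formula $\int t^{-2}\sin^2(t/2)e^{ikt}dt=\frac\pi2(1-|k|)_+$ gives
$$\mathcal Q(\zeta_1)=-1,\qquad\mathcal C(\zeta_1)=\sin x.$$
The first-order term $\chi_1$ of $\chi$ has zero $y$-mean. Hence, for some function $v$,
$$\mathcal V=\tfrac12+\alpha g\zeta_1+\alpha^2\big(g\zeta_2+v(\varphi)\big)+O(\alpha^3).$$

The coefficient of $\alpha^2e^{2ix}$ in the first equation of (16) gives
$$\dot z+\tfrac i2z+ig=0,\qquad\text{so}\qquad z_l=-\frac{g_l}{\nu\cdot l+\frac12}.$$
The coefficient of $\alpha^3e^{ix}$, averaged over $\varphi$, gives
$$\langle gz\rangle+\langle v\rangle=-\tfrac12\langle b^2\rangle.$$

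Now use $\nu_y+\mathrm d_t\chi=\mathcal V(\varphi,y+\chi)$. At order $\alpha$ it gives $\chi_1=ize^{iy}+\text{c.c.}$ At order $\alpha^2$, after averaging in $(\varphi,y)$, it gives
$$\kappa=\langle v\rangle+\langle g\chi_1\,\partial_y(2\cos y)\rangle=\langle v\rangle+2\langle gz\rangle=-\tfrac12\langle b^2\rangle+\langle gz\rangle=-\mathcal K.\qquad∎$$

## 7. The disc and the proof of Theorem B

**Lemma 7.** *Let $\lambda=0$ and $m\ge2$. The formal series at the disc with the single mode $m$ satisfies*
$$w/\langle w\rangle=1+2ae^{-iy}+O(a^3),\qquad\nu=\tfrac12-m(m-1)a^2+O(a^4),\qquad c=\tfrac12-2(m-1)a^2+O(a^4).$$
*In particular, $T=-m(m-1)$ and $c^\flat=1/m$.*

*Proof.* By the Cauchy–Pompeiu formula, the Euler velocity inside a patch is $\frac i2(z-\overline{C(z)})$, where $C(z)=\frac1{2\pi i}\oint\bar\zeta\,d\zeta/(\zeta-z)$. For analytic curves near the circle, the Taylor series of $C$ converges beyond the boundary. Thus $F=0$ reads
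$$\partial_\nu w+(c-\tfrac12)w+\tfrac12\sum_{k\ge1}t_k\,(w^*)^{km-1}e^{-iky}=0,\qquad t_k=\langle w^*Ew^{-km}e^{-iky}\rangle .$$
This equation is homogeneous in $w$, so we may divide $w$ by its mean. By the selection rule, $w_{\pm k}$ and $t_k$ are $O(a^k)$. Also $w_1+w_{-1}=2a+O(a^3)$. Put $v=w_{-1}$.

Modes $1$ and $2$ of the equation give $w_1=O(a^3)$ and $w_2=O(a^4)$. Then $t_2=w_{-2}+O(a^4)$, and mode $-2$ gives $w_{-2}=O(a^4)$. Consequently $t_1=v+w_1+O(a^5)$. Modes $0$, $1$ and $-1$ now give, respectively,
$$c-\tfrac12=-\tfrac{m-1}2v^2+O(a^4),\qquad w_1=-\tbinom{m-1}2v^3+O(a^5),\qquad\nu=c+\frac{w_1}{2v}+O(a^4).$$
Substitute $v=2a+O(a^3)$. ∎

This agrees with Lemma 6. For the Euler disc, $\Gamma_1=\frac14$, $\Gamma_2=-\frac14$ and $g=-\frac12$, so $\mathcal K=1=-\lim T/m^2$.

**Proof of Theorem B.** The analytic functions $\varpi_n(\lambda)$, $n\ge1$, are linearly independent. Indeed, the coefficient of $\log\lambda$ in $\varpi_n$ is $\pm nI_n^2$, which vanishes to order exactly $2n$ at $0$. So, outside a countable set of $\lambda$, the numbers $\varpi_n$ are rationally independent.

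For such $\lambda$, take the disc with all angles passive, $\nu_p^0=\varpi_{j_p}$ and $U=1$. The eigenvalues are $\nu^0\cdot l-\varpi_{j\cdot l}$, $l\notin\mathbb L$. By rational independence they vanish only on $C_0$, and two of them coincide only within one translate of $C_0$ by $\mathbb L$. Take these translates and the remaining singletons as blocks. For fixed $l$ we have $\varpi_n-\varpi_{n-j\cdot l}\to0$ as $|n|\to\infty$, so (R4) holds. Thus the disc is regular.

The twist $T(\lambda)$ is computed from finitely many Fourier coefficients, analytic in $\lambda$, and from finitely many divisors that do not vanish identically. It is therefore meromorphic near $(0,\infty)$. We show that $\det T\not\equiv0$ by letting $\lambda\to0$.

Additive constants in $G$ affect neither $N$ nor $DL$. Up to such a constant, $G_1$ and $G_2$ converge locally uniformly to their Euler values. The series with one mode $m$ involves only the divisors $k\varpi_m$ and, for $|k|\ge2$, $k\varpi_m-\varpi_{km}$. These have nonzero limits, so its coefficients converge to those of Lemma 7. In particular,
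$$T_{pp}\to-j_p(j_p-1).$$

For $p\ne p'$, put $n=j_p$, $m=j_{p'}$ and $a=a_{p'}$. Let $B_0+aB_1+a^2B_2+\cdots$ be the operator $B$ along the one-mode series with mode $m$. By (8), $A\rho_p=0$ as a formal series. Take the part linear in $a_p$ with $\varphi_p$-frequency $1$, and set all amplitudes other than $a_p$ and $a$ to zero. This gives a null vector $e^{i\varphi_p}+a\varrho+\cdots$.

At order $a$, the function $\varrho$ is obtained from $B_1e^{i\varphi_p}$ by division by $\varpi_n\pm\varpi_m-\varpi_{n\pm m}$. These divisors have nonzero limits. At order $a^2$,
$$T_{pp'}=\big(B_2e^{i\varphi_p}+B_1\varrho\big)_{e_p}.$$
So every entry of $T$ has a finite limit.

Now let $n>m$. At $\lambda=0$ we have $G_w=-\log|e^{is}-1|-\frac12\log(XX^*)$, and by Lemma 7
$$X/\langle w\rangle=1-2ae^{-i\varphi_{p'}}\sum_{k=1}^{m-1}e^{-iks}+O(a^3).$$
The terms of order $a$ in $G_w$ have $s$-frequencies smaller than $n$ in modulus, so $B_1e^{i\varphi_p}=0$. The terms of order $a^2$ are constant or have $\varphi_{p'}$-frequency $\pm2$, so $(B_2e^{i\varphi_p})_{e_p}=0$.

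The limit of $T$ is therefore triangular with nonzero diagonal. Hence $\det T$ has only countably many zeros. Let $\mathcal E$ consist of these zeros, for all finite sets of modes, together with the values of $\lambda$ excluded above.

For $\lambda\notin\mathcal E$, apply Proposition 4 with $q=2d+2$ and dyadic $\varepsilon$. The amplitudes obtained fill all but $o(\varepsilon^{d/2})$ of the cube $(0,\sqrt\varepsilon\,]^d$, which gives density one. By assertion 1,
$$\operatorname{Re}w=1+2\sum a_p\cos\varphi_p+O(|a|^2),\qquad\operatorname{Im}w=O(|a|),$$
and $(c,\nu)=(\varpi_1,\nu^0)+O(|a|^2)$. This gives the stated expansions. Assertion 3 gives non-resonance for $\Omega\ne c^\flat-\varpi_1$. Injectivity follows from assertion 1 and the next lemma. ∎

**Lemma 8.** *Let $d\le\infty$ and $\|w-1\|_*<\frac12$. Suppose that (4) solves (2) for every $\varphi$, with $\nu$ non-resonant. Suppose also that for every $p$ there is an $l$ with $w_l\ne0$, $l_p=\pm1$ and $l_{p'}=0$ for $p'>p$. Then $\varphi\mapsto\mathcal D(\varphi)$ is injective.*

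*Proof.* If $\mathcal D(\varphi)=\mathcal D(\varphi')$, choose $s$ with $Z_\varphi(0,s)=Z_{\varphi'}(0,0)$. By uniqueness of the solution and of its particle trajectories,
$$e^{is}w(\varphi+js+\nu t)=w(\varphi'+\nu t)\qquad\text{for all }t.$$
Averaging in $t$ gives $e^{is}=1$, since $\langle w\rangle\neq0$. By density, $w(\varphi+\cdot)=w(\varphi'+\cdot)$. The nonzero coefficients then give $\varphi_p=\varphi'_p$ successively for $p=1,2,\dots$ ∎

## 8. Proof of Theorem A

Call a compact subset of positive measure of a set $O$ from Proposition 4 a *good family* if, at each of its points:

- $|\nu\cdot l+\frac12|$ has a polynomial lower bound, and $\mathcal K>0$;
- $c^\sharp\ne c$, and $\omega=\nu-cj$ is non-resonant.

**Lemma 9.** *Let $(w^0,c^0,\nu^0)$ be regular on $\mathbb T^d$, with only the last angle passive. Assume that $T<0$, that $c^\flat\ne c^0$, and that*
$$|\nu^0\cdot l+\tfrac12|\ge\gamma(1+|l|)^{-\tau}\qquad(l\ne-e_d).$$
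*Assume also that the number $\mathcal K^0$, computed from (13) in the active variables, is positive. Then for all small $\varepsilon$, the set $O$ of Proposition 4 with $q=2d$ contains a good family.*

*Proof.* Restrict to $|\eta|\le\varepsilon^2$ and $\varepsilon/2\le\xi\le\varepsilon$. This part of $O_0$ has measure comparable to $\varepsilon^{2d-1}$. Remove $O_0\setminus O$ and the sets $\{|\nu\cdot l+\frac12|<\varepsilon^{q}|l|^{-d-1}\}$, $l\ne0$. Their total measure is $O(\varepsilon^{2d})$, so a set of positive measure remains. On it, $|\nu-\nu^0|=O(\varepsilon)$, and $\nu_d<\nu_d^0$ because $T<0$.

As $\varepsilon\to0$, the functions $b$ and $g$ converge to $b^0$ and $g^0$ in a fixed space $\mathcal A_{\sigma''}$. Put $\vartheta=1/(2\tau+2)$. For $|l|\le\varepsilon^{-\vartheta}$ and $l\ne-e_d$, the ratio $(\nu\cdot l+\frac12)/(\nu^0\cdot l+\frac12)$ tends to $1$ uniformly. The terms of (13) with $|l|>\varepsilon^{-\vartheta}$ contribute at most
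$$C\varepsilon^{-q}\sum_{|l|>\varepsilon^{-\vartheta}}|l|^{d+1}e^{-2\sigma''|l|}\to0.$$
Thus
$$\mathcal K=\mathcal K^0+o(1)+\frac{g_{-e_d}^2}{\frac12-\nu_d}.$$
If $\nu_d^0\ne\frac12$, the last term tends to zero, because $g^0_{-e_d}=0$. If $\nu_d^0=\frac12$, it is nonnegative, because $\nu_d<\nu_d^0$. In both cases $\mathcal K>0$ for small $\varepsilon$.

The remaining conditions hold almost everywhere, by assertion 3 of Proposition 4 with $\Omega=0$. Take a compact subset of positive measure. ∎

**The first mode.** Take the disc with the single passive mode $m$, as at the end of Section 5. It has $\mathcal K^0>0$. For large $m$, Lemma 6 gives $T<0$ and $c^\flat\ne\varpi_1$, since $c^\flat\to0$. For $\lambda=0$ and any $m\ge3$, Lemma 7 gives $T<0$ and $c^\flat=1/m\ne\frac12$. Lemma 9 yields a good family of dimension $1$, as close to the disc as we wish.

**The inductive step.** Given a good family of dimension $d$, choose a member $(w^{(d)},c^{(d)},\nu^{(d)})$ and a sequence of modes $J$ by Lemma 5. This member has $\mathcal K>0$ and $c^\sharp\ne c^{(d)}$. By Lemma 6, we can fix $J=j_{d+1}>j_d$ with $T_J<0$ and $c^\flat\ne c^{(d)}$. Lemma 9 then gives a good family of dimension $d+1$.

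We choose $\varepsilon$ after $J$. So, for any prescribed $\delta_d>0$, we can make all members of the new family satisfy
$$\|w-w^{(d)}\|_*+|c-c^{(d)}|+\max_{p\le d}|\nu_p-\nu_p^{(d)}|<\delta_d .$$

Choose the $\delta_d$ so that their sum, together with the distance in the first step, is less than $\min(\delta,\frac12)$. Require also that, after stage $d$, the total change in each of the following finitely many nonzero numbers is less than half its modulus:

- the numbers $\nu\cdot l$ and $\omega\cdot l$, for $l\in\mathbb Z^d$ with $0<|l|\le d$;
- the $d$ Fourier coefficients supplied so far by assertion 1 of Proposition 4.

Together with Lemma 8, this proves Theorem A for finite $d$.

**The limit.** The functions $w^{(d)}$ converge in $\|\cdot\|_*$ to a continuous function $w$ on $\mathbb T^{\mathbb N}$. The numbers $c^{(d)}$ converge, and so does $\nu_p^{(d)}$ for each $p$.

Up to an arbitrarily small error in $\|\cdot\|_*$, all the $w^{(d)}$ depend on a fixed finite number of angles. Hence the curves (4) converge uniformly for bounded $t$ and $|\operatorname{Im}s|\le1$. They satisfy the uniform chord bound $|X|\ge\frac12$. We may therefore pass to the limit in the time-integrated form of (2). The limit curves solve (2) and enclose area $\pi$.

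By the choice of the $\delta_d$, both $\nu$ and $\omega=\nu-cj$ are non-resonant, and Lemma 8 applies. So $w$ defines a non-resonant patch torus of infinite dimension.

The map $\varphi\mapsto\partial\mathcal D(\varphi)$ is continuous, for instance in the Hausdorff metric, and injective on a compact space. Each motion $t\mapsto\partial\mathcal D(\varphi+\omega t)$ is therefore almost periodic, and each $e^{i\omega_pt}$ is a continuous function of the state. If the motion were quasi-periodic, all the $\omega_p$ would lie in a finitely generated group. This contradicts their rational independence. ∎
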